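\documentclass[letterpaper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\supp}{supp}
\def\eps{\varepsilon}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\tO{\widetilde{O}}
\def\one{\mathbf{1}}
\def\hL{\widehat{L}}
\def\sB{\mathcal{B}}
\def\sC{\mathcal{C}}
\def\sE{\mathcal{E}}
\def\sG{\mathcal{G}}
\def\sS{\mathcal{S}}
\def\sT{\mathcal{T}}

\title{Tight Sketching and Streaming Bounds for Weighted\\ Spectral Sparsification at Every Accuracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors, the sketching dimension of spectral sparsification for $n$-vertex graphs with nonzero weights in $[1,W]$, for every accuracy and every polynomially bounded $W\ge2$. For a $(1\pm\eps)$-spectral sparsifier the answer is
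\[
 n/\eps^2+\min\bigl\{n^{6/5}/\eps^{4/5},\ n\sqrt W/\eps\bigr\},
\]
capped at $n^2$. For an approximation factor $\kappa\ge2$ it is $n+\min\{n^{6/5}/\kappa^{2/5},\,n\sqrt{W/\kappa}\}$. The previous bounds were $\tO(n^{6/5}/\eps^4)$, by Chen, Khanna, and Li (FOCS 2022), and $\Omega(n^{6/5})$ for $\eps=0.01$ and $W=\Theta(n^5)$, by Chen, Chen, and Yang (2026). We improve both.

We also prove that any one-pass algorithm for strict turnstile streams of polynomial length needs $\Omega(\min\{n^2,\,n/\eps^2+n^{6/5}/\eps^{4/5}\})$ bits, which our sketch matches up to polylogarithmic factors. This answers a question of Chen, Chen, and Yang.
\end{abstract}

\section{Introduction}\label{sec:intro}

A sparsifier is a small graph that can stand in for a large one. Cut sparsifiers~\cite{BK15} retain the approximate value of every cut, and spectral sparsifiers~\cite{ST11} retain the approximate energy of every vertex potential. For error $\eps$, both exist with $O(n/\eps^2)$ edges~\cite{BSS12}.

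We begin with the definitions. For a vertex pair $e=uv$, let $\chi_e\in\R^n$ be the difference of the unit vectors of $u$ and $v$. A weight vector $w\in\R^{\binom n2}$ has Laplacian $L_w\coloneqq\sum_e w_e\chi_e\chi_e^\top$. A symmetric matrix $\hL$ is a \emph{$(1\pm\eps)$-spectral sparsifier}, respectively a \emph{$\kappa$-approximation}, of $L_w$ if
\[
 (1-\eps)L_w\preceq\hL\preceq(1+\eps)L_w,\qquad\text{respectively}\qquad L_w\preceq\hL\preceq\kappa L_w .
\]
We write $\sG_W$ for the set of weight vectors with entries in $\{0\}\cup[1,W]$. A \emph{linear sketch} of dimension $N$ consists of a random matrix $A$ with $N$ rows, drawn without looking at $w$, and a measurable recovery algorithm that sees only $A$ and $Aw$. Such a sketch can be maintained in a \emph{turnstile stream}, where each update raises or lowers one edge weight.

For unweighted graphs, dimension $\tO(n/\eps^2)$ suffices for cuts~\cite{AGM12} and for spectral sparsifiers~\cite{KLMMS17}. Chen, Khanna, and Li~\cite{CKL22} began the study of weighted graphs. Their bound for cuts was $\tO(n/\eps^3)$, and Lin, Mirrokni, and Woodruff~\cite{LMW26} reduced it to $\tO(n/\eps^2)$, matching the bit lower bound of~\cite{ACK16}. For spectral sparsifiers, \cite{CKL22} obtained dimension $\tO(n^{6/5}/\eps^4)$. They also proved a lower bound of $n^{21/20-o(1)}$ for \emph{incidence sketches}, in which each row reads only edges at one vertex. Recently, Chen, Chen, and Yang~\cite{CCY26} proved that arbitrary sketches need dimension $\Omega(n^{6/5})$ when $\eps=0.01$ and the weight ratio may be of order $n^5$.

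These results fix the exponent of $n$ at one accuracy. They leave a gap that is polynomial in $1/\eps$, and they do not say how coarse the approximation, or how small the weight ratio, must be for nearly linear dimension to suffice. Whether the lower bound holds for general streaming algorithms was posed as an open problem in~\cite{CCY26}.

\subsection{Our Results}

We answer all of these questions. The first theorem gives the dependence on $\eps$ and $W$.

\begin{theorem}\label{thm:eps}
Let $0<\eps\le3/4$ and $2\le W\le n^{O(1)}$. The least dimension of a linear sketch that computes a $(1\pm\eps)$-spectral sparsifier with probability at least $0.6$ on every input in $\sG_W$ is $\Omega(D)$ and $\tO(D)$, where
\[
 D\coloneqq\min\biggl\{n^2,\ \frac n{\eps^2}+\min\Bigl\{\frac{n^{6/5}}{\eps^{4/5}},\ \frac{n\sqrt W}{\eps}\Bigr\}\biggr\}.
\]
\end{theorem}

At constant accuracy, the bound $\Omega(n^{6/5})$ therefore holds already for $W=n^{2/5}$, and the exponent $2/5$ cannot be lowered. For $\eps\le n^{-1/6}$, spectral sparsifiers cost $\tO(n/\eps^2)$, the same as cut sparsifiers. The second theorem covers the remaining accuracies.

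\begin{theorem}\label{thm:kappa}
Let $\kappa\ge2$ and $2\le W\le n^{O(1)}$. The least dimension of a linear sketch that computes a $\kappa$-approximation with probability at least $0.6$ on every input in $\sG_W$ is $\Omega(D')$ and $\tO(D')$, where
\[
 D'\coloneqq n+\min\bigl\{n^{6/5}/\kappa^{2/5},\ n\sqrt{W/\kappa}\bigr\}.
\]
\end{theorem}

Thus the best factor achievable in nearly linear dimension is $\min\{\sqrt n,W\}$, up to polylogarithmic factors. In both theorems the lower bound allows arbitrary real sketches and arbitrary symmetric outputs. The upper bounds use incidence sketches with entries in $\{0,\pm1\}$, succeed with high probability, and output reweighted subgraphs. These can be sparsified further by~\cite{BSS12}.

\paragraph{Turnstile streaming.}
A stream of $\pm1$ weight updates is \emph{strict} if no weight is ever negative. We charge a streaming algorithm for the bits it keeps between updates, and give it free access to a random string.

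\begin{theorem}\label{thm:stream}
Consider one-pass algorithms that succeed with probability at least $2/3$ on every strict stream of at most $n^{54}$ updates. For $0<\eps\le1/2$, computing a $(1\pm\eps)$-spectral sparsifier requires $\Omega(\min\{n^2,\,n/\eps^2+n^{6/5}/\eps^{4/5}\})$ bits. For $2\le\kappa\le n$, computing a $\kappa$-approximation requires $\Omega(n+n^{6/5}/\kappa^{2/5})$ bits. Both bounds are attained, up to polylogarithmic factors, on streams of any polynomial length.
\end{theorem}

The exponent $54$ is not optimized. The hard streams use polynomially large integer weights, so this theorem does not track the dependence on $W$.

\section{Technical Overview}\label{sec:overview}

\paragraph{The hard distributions.}
Following the block constructions of~\cite{CKL22,CCY26}, we arrange randomly labeled blocks of $\Theta(t)$ vertices along a path of length $\ell$. Nearby blocks are joined by edges with noisy weights of order $\sqrt\ell$. The two ends are joined by $m\approx\eps^{-2}$ \emph{query edges} with noisy weights of order one. The path has conductance about $t^2/\sqrt\ell$. If $\ell\approx t^4/m^2$, a sparsifier must therefore notice a change of order $\sqrt m$ in the total query weight. We show that a sketch of dimension much less than $nt$ misses such a change. The relations $n\approx t^5/m^2$ and $W\approx t^2/m$ then give the two superlinear terms in Theorem~\ref{thm:eps}.

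\paragraph{Kernel vectors that cancel.}
For each query edge we build a vector in the kernel of the sketch that equals one on that edge and has norm $O(\sqrt\ell)$ elsewhere. We need the sum of the $m$ vectors to have norm $O(\sqrt{m\ell})$. To achieve this, we make the main part of each vector change sign when the endpoints of its query are exchanged. Different queries are then orthogonal in expectation.

\paragraph{Sparsifying from coarse estimates.}
As in~\cite{CKL22}, we sample vertices, an idea that goes back to~\cite{FKN21}, and estimate an edge weight through the graph of squared weights. The difficulty is that we can afford only coarse estimates for most sampled edges, and their errors are dependent. For cuts, \cite{LMW26} overcomes this difficulty with unbiased estimates. We use a matrix version of the recursive estimator of Braverman and Ostrovsky~\cite{BO10}. It multiplies each coarse error by a fresh random sign, so the estimates may be biased and arbitrarily dependent.

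\paragraph{Large approximation factors.}
A smaller sketch cannot find every spectrally important edge. We prove that the weights can be lowered, each by a factor of at most $\kappa$, so that every edge is found at a rate comparable to its new leverage score. The reweighting is in the spirit of~\cite{CLMMPS15}. The main work is to bound how far the weights drop.

\paragraph{Comparison with the proof in \cite{CCY26}.}
From that paper we take leverage-score averaging, the reserve and auxiliary sets, routing around failed transitions, the Beta noise, and the use of an anchor clique. Their proof has one query edge and uses a very heavy anchor to pass to incidence sketches. We work directly in the kernel and give every block its own part of the anchor. This, together with a constant bound on the norm of each transition, yields the optimal weight ratio. The sign symmetry yields the dependence on $\eps$.

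\paragraph{Paper organization.}
Section~\ref{sec:prelim} lists our tools. Section~\ref{sec:hard} reduces the sketching lower bounds to a statement about kernel vectors, which Section~\ref{sec:lower} proves. Sections~\ref{sec:small} and~\ref{sec:large} give the two upper bounds, and Section~\ref{sec:stream} treats streams.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Basic notation.}
We assume that $n$ is sufficiently large and put $\lambda\coloneqq\log_2n$. A \emph{slot} is a vertex pair, and an \emph{edge} is a slot of positive weight. We write $\one_e$ for a standard unit vector, $w^2$ for the entrywise square of $w$, and $\Delta_e\psi\coloneqq\chi_e^\top\psi$. Given a slot $e$, another slot is \emph{outer} if it shares an endpoint with $e$ and \emph{inner} otherwise. ``With high probability'' (w.h.p.) means with probability $1-n^{-c}$, where the constant $c$ can be made as large as we wish.

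\subsection{Electrical Networks}

For weights $g\ge0$, the \emph{effective conductance} between the endpoints of a slot $e$ is $c_e(g)\coloneqq\min\{\psi^\top L_g\psi:\Delta_e\psi=1\}$. The minimum is attained by some $\psi\in[0,1]^n$. The \emph{leverage score} of an edge $e$ is $g_e/c_e(g)\le1$. We use the following standard facts.
\begin{itemize}
\item (Thomson's principle.) $1/c_e(g)$ is the minimum of $\sum_fi_f^2/g_f$ over unit flows $i$ between the endpoints of $e$.
\item The minimizing \emph{electrical flow} is acyclic, so it is a convex combination of consistently directed simple paths. By reciprocity and the maximum principle, $|i_f|$ is at most the leverage score of $f$.
\item Leverage scores sum to the rank of $L_g$, and merging vertices increases none of them.
\end{itemize}
The \emph{noise} at a slot $e$ in a graph with weights $h$ is
\[
 \sigma_e(h)\coloneqq\min\Bigl\{\Bigl(\sum_{f\ne e}h_f^2(\Delta_f\psi)^2\Bigr)^{1/2}:\Delta_e\psi=1\Bigr\}.
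\]
Its square is monotone in $h$ and superadditive over edge-disjoint subgraphs. The leverage score of $e$ under the weights $h^2$ is $h_e^2/(h_e^2+\sigma_e(h)^2)$.

\begin{lemma}\label{lem:clean}
Suppose that the nonzero entries of $w$ are at least one, that $L_w\preceq\hL\preceq\kappa(L_w+\gamma I)$, and that $\kappa\gamma n^2<1$. Then a $\kappa(1+\gamma n^2)$-approximation of $L_w$ can be computed from $\hL$.
\end{lemma}
\begin{proof}
The minimum of $\psi^\top\hL\psi$ subject to $\psi_u-\psi_v=1$ is at least $1/n$ if $u,v$ are connected. Otherwise the indicator of a component shows that it is at most $\kappa\gamma n<1/n$. So $\hL$ determines the components, and hence the projection $\Pi$ onto the range of $L_w$. The nonzero eigenvalues of $L_w$ are at least $n^{-2}$, so $\Pi\preceq n^2L_w$, and we output $\Pi\hL\Pi$.
\end{proof}

\subsection{Kernel Vectors and Shifted Noise}

Let $P$ be the orthogonal projection onto the row space of a matrix. Its diagonal entries sum to the rank. If $P_{ee}<1$, then $z\coloneqq(I-P)\one_e/(1-P_{ee})$ lies in the kernel of the matrix, and
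\begin{equation}\label{eq:kernel}
 z_e=1,\qquad\|z-\one_e\|_2^2=P_{ee}/(1-P_{ee}).
\end{equation}
For $\omega\ge0$ and $z$ supported on $\supp\omega$, put $\|z\|_\omega^2\coloneqq\sum_{e\in\supp\omega}z_e^2/\omega_e^2$. A \emph{perturbation} of $\omega$ is the random vector $(\omega_eZ_e)_e$, where the variables $Z_e-1$ are independent and $\mathrm{Beta}(3,3)$. Thus $Z_e\in[1,2]$. We write $\TV$ for total variation distance.

\begin{lemma}[\cite{CCY26}]\label{lem:shift}
If $w$ is a perturbation of $\omega$ and $\supp z\subseteq\supp\omega$, then $\TV(w,w+z)\le\sqrt{10}\,\|z\|_\omega$.
\end{lemma}
\begin{proof}
The square root of the density of $Z_e$ is $u(x)=\sqrt{30}(x-1)(2-x)$ on $[1,2]$, and $\int(u')^2=10$. Hence a shift by $a$ has squared Hellinger distance $\frac12\int(u(x)-u(x-a))^2\,dx\le5a^2$. This quantity is subadditive over independent coordinates, and $\TV$ is at most $\sqrt2$ times the Hellinger distance.
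\end{proof}

\subsection{Concentration and CountSketch}

We use three matrix inequalities from~\cite{Tro12}, in dimension at most $n$. Let $X_i$ be independent positive semidefinite matrices with $\|X_i\|\le\alpha$. Then w.h.p.\ $\|\sum X_i\|=O(\|\sum\E X_i\|+\alpha\lambda)$. If also $\sum\E X_i\succeq I/3$ and $\alpha=o(1/\lambda)$, then w.h.p.\ $\sum X_i\succeq I/4$. We call these the matrix Chernoff bounds. Third, for fixed symmetric $X_i$ and independent uniform signs $s_i$, w.h.p.\ $\|\sum s_iX_i\|=O(\sqrt{\lambda\|\sum X_i^2\|})$.

CountSketch~\cite{CCF04} with parameter $B$ takes $O(B\lambda)$ random measurements with coefficients in $\{0,\pm1\}$. For a fixed vector $y$ of polynomial length, w.h.p.\ it estimates every coordinate within $\|y'\|_2/\sqrt B$, where $y'$ is $y$ without its $B$ entries of largest magnitude.

\section{Hard Distributions and a Reduction to Kernel Vectors}\label{sec:hard}

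\subsection{The Hard Distributions}

Given integers $t\ge m\ge1$ and a real $\kappa\ge1$, set
\[
 s\coloneqq4\cdot10^9t,\qquad b\coloneqq s+2t,\qquad\ell\coloneqq\bigl\lceil(10^{12}\kappa b^2/m)^2\bigr\rceil,\qquad\Lambda\coloneqq10^{10}\sqrt\ell .
\]
We assume that, for a sufficiently small absolute constant $c_0$,
\begin{equation}\label{eq:admissible}
 m\le t\le c_0\min\bigl\{(nm^2/\kappa^2)^{1/5},\ \sqrt{Wm/\kappa}\bigr\}.
\end{equation}
Then $(\ell+1)b\le n/2$ and $2\Lambda\le W$. By Bertrand's postulate there is a prime $p$ with $n/4\le(t+2)p\le n/2$, and it satisfies $p>\ell\ge t+2$.

Our template has positions $0,\dots,\ell$. Position $i$ holds a \emph{reserve} $\sT_i$ of $t$ vertices and an \emph{auxiliary set} $\sS_i$ of $s$ vertices. In addition, position $0$ holds $x_1,\dots,x_m$ and position $\ell$ holds $y_1,\dots,y_m$. A separate \emph{anchor} $\sC$ has $(t+2)p$ vertices, and all remaining vertices are isolated. We label the template by a uniformly random permutation $\pi$ of $[n]$.

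The \emph{query edges} are $q_a\coloneqq x_ay_a$, and $Q$ is the set of them. The \emph{base weights} $\omega$ equal $1$ on $Q$ and $\Lambda$ inside $\sC$. On a slot between positions $i$ and $j$, possibly equal, the base weight is $\Lambda2^{-|i-j|}$ whenever this is at least one. All other base weights are zero. These rules are consistent because $2^\ell>\Lambda$, and every perturbation of $\omega$ lies in $\sG_W$.

Let $\phi$ equal $i/\ell$ at position $i$ and zero elsewhere. Then $|\Delta_q\phi|=1$ for $q\in Q$. Each position holds at most $b$ vertices, and $\sum_{L\ge1}L^22^{-L}=6$, so
\begin{equation}\label{eq:energy}
 \sum_{e\notin Q}\omega_e(\Delta_e\phi)^2\le\frac{6(\ell+1)b^2\Lambda}{\ell^2}\le\frac m{8\kappa},
 \qquad\max_{e\notin Q}\omega_e(\Delta_e\phi)^2\le\frac{2\Lambda}{\ell^2}\le1 .
\end{equation}

\subsection{Reduction to Kernel Vectors}

The lower bounds rest on the following lemma, which we prove in Section~\ref{sec:lower}.

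\begin{lemma}\label{lem:main}
Assume \eqref{eq:admissible}, and fix a matrix $A$ with $N\le10^{-11}nt$ rows. With probability at least $0.99$ over $\pi$, there are a set $Q'\subseteq Q$ with $|Q'|\ge m/2$ and a vector $v$ supported on $\supp\omega\setminus Q$ such that
\[
 A\Bigl(v+\sum_{q\in Q'}\one_q\Bigr)=0,\qquad\|v\|_\omega^2\le m/1000 .
\]
\end{lemma}

In the next two proofs we fix $A$ and the randomness of the recovery algorithm. By averaging, it suffices to bound the success probability below $0.6$ on an input distribution that does not depend on them.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:kappa}]
Take $m=1$, write $q=q_1$, and let $t$ be the integer part of the right side of \eqref{eq:admissible}. Suppose that $t\ge1$ and $N\le10^{-11}nt$. Let $w$ be a perturbation of $\omega-\one_q$. The input is $w$ or $w+\one_q$, with equal probability.

By \eqref{eq:energy}, a correct output has $\phi^\top\hL\phi\le1/4$ in the first case and $\phi^\top\hL\phi\ge1$ in the second. For $\pi$ as in Lemma~\ref{lem:main}, we have $A(w+\one_q)=A(w-v)$. By Lemma~\ref{lem:shift}, the sketches in the two cases are then within distance $0.1$. The success probability is thus at most $0.01+0.55<0.6$.

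It remains to prove $N=\Omega(n)$, which also covers $t=0$. Let $\omega$ be the indicator of a matching $F$ with $\lfloor n/2\rfloor$ edges, and let $q$ be uniform in $F$. Suppose $N\le10^{-6}|F|$, and apply \eqref{eq:kernel} to the columns of $A$ in $F$. With probability at least $0.99$ we have $P_{qq}\le10^{-4}$, which gives a kernel vector $\one_q+v$ with $\|v\|_2^2\le1/1000$. The same argument now applies, with $\phi$ the indicator of one endpoint of $q$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:eps}]
Four times a $(1\pm3/4)$-spectral sparsifier is a $7$-approximation. The previous proof therefore covers $\eps\ge10^{-3}$, and we assume $\eps<10^{-3}$.

\paragraph{The term $n/\eps^2$.}
Let $d\coloneqq\min\{n,\lfloor10^{-5}\eps^{-2}\rfloor\}$. Let $F$ be the edge set of $\lfloor n/d\rfloor$ disjoint $d$-cliques, so $k\coloneqq|F|\ge nd/8$. Draw $w$ uniformly from $[1,2]^F$. Since $\|L_w\|\le2d$, a correct output satisfies $\|\hL-L_w\|_F^2\le4n\eps^2d^2$. Its off-diagonal entries thus locate $w$ within squared distance $2n\eps^2d^2\le1.6\cdot10^{-4}k$.

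Suppose $N\le j\coloneqq\lfloor k/2\rfloor$, and choose a subspace $V\subseteq\R^F\cap\ker A$ of dimension $k-j$. The output is constant on each translate of $V$, so the successful inputs in that translate lie in a ball of squared radius $1.6\cdot10^{-4}k$. The projection of the cube onto $V^\perp$ lies in a ball of squared radius $k/4$. An $a$-dimensional ball of radius $r$ has volume at most $(18r^2/a)^{a/2}$. The success probability is therefore at most $14^{j/2}\cdot0.006^{(k-j)/2}<0.6$. Hence $N=\Omega(\min\{n^2,n/\eps^2\})$.

\paragraph{The remaining term.}
Take $\kappa=1$ and $m\coloneqq\lfloor10^{-6}\eps^{-2}\rfloor$, and let $t$ be the integer part of the right side of \eqref{eq:admissible}. If $t<m$, the remaining term is $O(n/\eps^2)$ and we are done. Otherwise it is $\Theta(nt)$. Suppose $N\le10^{-11}nt$, and let the input $w$ be a perturbation of $\omega$.

Fix $\pi$ as in Lemma~\ref{lem:main} and put $z\coloneqq(v+\sum_{q\in Q'}\one_q)/(40\sqrt m)$. Then $Az=0$, and $\TV(w,w+z)\le0.1$ by Lemma~\ref{lem:shift}. By \eqref{eq:energy} and Cauchy--Schwarz, $|\phi^\top L_v\phi|\le\|v\|_\omega\sqrt{m/8}\le m/6$. Therefore
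\[
 \phi^\top L_z\phi\ge\sqrt m/120>6\eps m .
\]
Every possible input has $\phi^\top L_w\phi\le3m$. So two possible inputs that differ by $z$ have the same sketch but no common correct output. The set $G$ of successful inputs is thus disjoint from $G+z$, while the probabilities of these two sets differ by at most $0.1$. Hence $G$ has probability at most $0.55$, and the overall success probability is below $0.6$.
\end{proof}

\section{Constructing the Kernel Vectors}\label{sec:lower}

This section proves Lemma~\ref{lem:main}. Until the last subsection we consider a single query edge $q=xy$.

\subsection{Local Kernel Vectors}

Identify the anchor in the template with $[t+2]\times\Z_p$. For a \emph{slope} $\theta\in\Z_p$, the lines $\{(u,\theta u+c):u\in[t+2]\}$ with $c\in\Z_p$ partition the anchor. Let $E_\theta$ be the set of slots contained in one of these lines. Since $p\ge t+2$ is prime, the sets $E_\theta$ are pairwise disjoint.

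For the analysis only, let $\theta_0,\dots,\theta_\ell$ be a uniformly random ordering of $0,\dots,\ell$. The $i$-th \emph{block} is $\sB_i\coloneqq(\sT_i,\sS_i,\theta_i)$. Given the labels of the anchor and of the query vertices, the blocks are exchangeable.

Let $\sB=(\sT,\sS,\theta)$ be a block and $e$ a slot disjoint from $\sT\cup\sC$. Put $F\coloneqq\binom{\sT\cup e}2\cup E_\theta$, and let $P$ project onto the row space of the submatrix of $A$ with columns $F$. Call $e$ \emph{good for $\sB$} if $P_{ee}\le1/2$. In that case \eqref{eq:kernel} defines a vector $k(e,\sB)\in\ker A$ supported on $F$. It equals one on $e$ and has norm at most one outside $e$.

\begin{lemma}\label{lem:good}
For each $i$, the query $q$ is good for $\sB_i$ except with probability $10^{-9}$.
\end{lemma}
\begin{proof}
The graph $F$ is a disjoint union of $p+1$ cliques of size $t+2$. It is edge-transitive and has at least $nt/8$ edges. Conditional on $F$, the query is therefore uniform in $F$, and $\E P_{qq}\le8N/(nt)$. Apply Markov's inequality.
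\end{proof}

\subsection{Transitions of Constant Norm}

Take distinct blocks $\sB=(\sT,\sS,\theta)$ and $\sB'=(\sT',\sS',\theta')$. Form a matrix $G$ with a column for each $u\in\sS\cup\{x\}$. This column is $k(uy,\sB)-k(uy,\sB')$ if $uy$ is good for both blocks, and zero otherwise. Every column lies in $\ker A$ and has norm at most two. Among the slots at $y$, only the $2t$ slots from $y$ to $\sT\cup\sT'$ can index nonzero rows of $G$. Let $P$ project onto the span of these $2t$ rows. We say that $x$ \emph{passes} from $\sB$ to $\sB'$ if $q$ is good for both blocks and
\[
 P_{xx}\le1/2,\qquad\|G(I-P)\one_x\|_2^2\le4\cdot10^9 .
\]
In that case put $g^x\coloneqq G(I-P)\one_x/(1-P_{xx})$. This vector has the following properties.
\begin{enumerate}
\item It lies in $\ker A$, and $\|g^x\|_2^2\le1.6\cdot10^{10}$.
\item It vanishes on all slots at $y$, by the choice of $P$.
\item It agrees with $k(q,\sB)-k(q,\sB')$ on all slots at $x$. Indeed, only column $x$ involves these slots, and its coefficient is one.
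\item The rest of its support lies inside $\sT$, inside $\sT'$, in $E_\theta\cup E_{\theta'}$, or between $\sS$ and $\sT\cup\sT'$.
\end{enumerate}
Define passing for $y$, and the vector $g^y$, by exchanging the roles of $x$ and $y$. We write $\sB\to\sB'$, and call this a \emph{transition}, if both $x$ and $y$ pass.

\begin{lemma}\label{lem:transition}
For fixed $i\ne j$, we have $\sB_i\to\sB_j$ except with probability $10^{-8}$.
\end{lemma}
\begin{proof}
Condition on $y$, the anchor labels, the two reserves and slopes, and the set $\sS_i\cup\{x\}$. Then $G$ and $P$ are fixed and $x$ is uniform in this set. So $\E P_{xx}\le2t/(s+1)$ and $\E\|G(I-P)\one_x\|_2^2\le\|G\|_F^2/(s+1)\le4$. Each of the two displayed conditions thus fails with probability at most $10^{-9}$. The same holds for $y$. Lemma~\ref{lem:good} and a union bound finish the proof.
\end{proof}

\subsection{Routing and Summing over the Queries}

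The next lemma is a greedy variant of the routing argument in~\cite{CCY26}.

\begin{lemma}\label{lem:route}
There is a rule, depending only on the relation $\to$, that with probability at least $0.999$ selects an increasing path of transitions from $\sB_0$ to $\sB_\ell$ whose steps $i\to j$ satisfy $\sum4^{j-i}\le10^4\ell$.
\end{lemma}
\begin{proof}
For $i<\ell$, call $\sB_i$ \emph{usable} if $\sB_i\to\sB_\ell$ and at most $\ell/100$ transitions out of $\sB_i$ are missing. By Markov's inequality, $\sB_i$ is unusable with probability at most $101\cdot10^{-8}$. Let $\sE$ be the event that $\sB_0$ is usable and at most $\ell/100$ blocks are unusable. It fails with probability at most $101^2\cdot10^{-8}$.

On $\sE$, start at $0$. From $i$, move to the first $j$ with $i<j<\ell$ such that $\sB_j$ is usable and $\sB_i\to\sB_j$. If there is none, move to $\ell$.

Fix $i<j$. Condition on the anchor and query labels, on the unordered set of blocks, and on $\sB_0,\sB_i,\sB_\ell$. This determines $\sE$ and the set of usable blocks, and leaves at least $\ell-2$ blocks in uniformly random order. The step $i\to j$ is used only if $\sB_i$ is usable and each block strictly between $i$ and $j$ is unusable or has no transition from $\sB_i$. On $\sE$, these blocks must then come from a fixed set of size at most $\ell/50$. So the step is used with probability at most $20^{-(j-i-1)}$. The expectation of $\sum4^{j-i}$, taken to be zero outside $\sE$, is at most $\ell\sum_{L\ge1}4^L20^{1-L}=5\ell$. Markov's inequality completes the proof.
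\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:main}]
Let $Q'$ be the set of queries for which Lemma~\ref{lem:route} succeeds. Then $|Q'|\ge m/2$ except with probability $0.002$. For $q_a=xy\in Q'$, write $k_i\coloneqq k(q_a,\sB_i)$ and define
\[
 z_a\coloneqq\tfrac12(k_0+k_\ell)+\tfrac12\sum_{\text{steps}}(g^x-g^y)\ \in\ \ker A .
\]
By properties 2 and 3, the sum telescopes on the slots at $x$ and at $y$. As a result, $z_a$ agrees with $k_0$ at $x$ and with $k_\ell$ at $y$. Let $f_a$ be the restriction of $\frac12\sum(g^x-g^y)$ to the slots that avoid $x$ and $y$. Then
\[
 z_a=\one_{q_a}+u_a+f_a,
\]
where $\|u_a\|_2\le2$ and $u_a$ is supported on slots of base weight $\Lambda$. For $q_a\notin Q'$, set $u_a=f_a=0$.

Each step $i\to j$ has $2^{j-i}\le100\sqrt\ell\le\Lambda$. By property 4, its contribution to $f_a$ is supported on slots of base weight at least $\Lambda2^{-(j-i)}$. Distinct blocks have distinct slopes, so every slot is used by at most two steps. Therefore
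\[
 \|f_a\|_\omega^2\le2\cdot1.6\cdot10^{10}\,\Lambda^{-2}\sum_{\text{steps}}4^{j-i}\le3.2\cdot10^{-6}.
\]

Now exchange the labels $x_a$ and $y_a$. This preserves the distribution of $\pi$. It does not change the transitions or the path for $q_a$, and it exchanges $g^x$ with $g^y$. So it negates $f_a$. It changes neither $f_{a'}$ for $a'\ne a$ nor the base weights on the supports of these vectors. Hence the cross terms in $\E\|\sum_af_a\|_\omega^2$ vanish, and this expectation is at most $3.2\cdot10^{-6}m$.

By Markov's inequality, $\|\sum_af_a\|_\omega^2\le m/2000$ except with probability $0.0064$. Since $m\le\ell$, we also have $\|\sum_au_a\|_\omega\le2m/\Lambda\le2\cdot10^{-10}\sqrt m$. The vector $v\coloneqq\sum_a(u_a+f_a)$ is as required.
\end{proof}

\section{Upper Bound for Small Error}\label{sec:small}

This section proves the upper bound in Theorem~\ref{thm:eps}. We use nested \emph{levels} $E_0\supseteq\dots\supseteq E_J$, where $E_0$ contains all slots and each slot survives to the next level independently with probability $1/2$. We take $J=O(\lambda)$ so that $E_J$ is empty w.h.p. For a vector $g$, let $g_e^{(j)}$ equal $2^jg_e$ if $e\in E_j$, and zero otherwise.

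\subsection{Sparsifying from Interval Estimates}

\begin{lemma}\label{lem:combine}
Fix $g\ge0$, a matrix $M\succeq L_g$, and $0<\delta\le1/10$. For $g_e>0$ put $r_e\coloneqq\chi_e^\top M^\dagger\chi_e$. Suppose that for each $j<J$ and $e\in E_j$ we are given an interval $[l_e^{(j)},u_e^{(j)}]\subseteq[0,\infty]$, determined by $E_0,\dots,E_j$ and by randomness independent of the levels. Suppose that w.h.p.\ every such interval contains $g_e^{(j)}$ and, if $g_e>0$, has width at most
\begin{equation}\label{eq:width}
 \delta\sqrt{g_e^{(j)}/r_e}+\delta^2/r_e .
\end{equation}
From the levels and intervals one can compute $\tilde g\ge0$ such that w.h.p.\ $\supp\tilde g\subseteq\supp g$ and $\pm(L_{\tilde g}-L_g)\preceq O(\delta\lambda^2)M$.
\end{lemma}

\begin{proof}
For $j=1,2,\dots$ in turn, raise $l_e^{(j)}$ to $2l_e^{(j-1)}$ if it is smaller. This preserves the hypotheses. A slot \emph{settles} at the first level $j$ with $e\in E_j$ and $u_e^{(j)}-l_e^{(j)}\le3\delta l_e^{(j)}$. It is \emph{active} at level $j$ if $e\in E_j$ and it has not settled at any level up to $j$. For $e\in E_j$, let $s_e^{(j)}$ be $-1$ if $e\in E_{j+1}$ and $+1$ otherwise. Then $g_e^{(j)}-g_e^{(j+1)}=s_e^{(j)}g_e^{(j)}$. If $E_J$ is empty, telescoping gives
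\[
 g_e=\sum_{j:\ e\text{ active at }j}s_e^{(j)}g_e^{(j)}+\sum_{j:\ e\text{ settles at }j}g_e^{(j)} .
\]
Define $\tilde g_e$ by the same formula with $l_e^{(j)}$ in place of $g_e^{(j)}$. (Output zero if $E_J$ is nonempty.) If $j$ is the last level that occurs, then $\tilde g_e=l_e^{(j)}-\sum_{i<j}l_e^{(i)}\ge0$. With valid intervals, $g_e=0$ implies $\tilde g_e=0$.

For $g_e>0$ put $X_e\coloneqq M^{\dagger/2}\chi_e\chi_e^\top M^{\dagger/2}$, so that $X_e^2=r_eX_e$ and $\sum g_eX_e\preceq I$. Let
\[
 H_j\coloneqq\sum_{e:\ 2^jg_er_e\le2}g_e^{(j)}X_e .
\]
By the matrix Chernoff bound, $\|H_j\|=O(\lambda)$ w.h.p. If $g_e^{(j)}r_e\ge1$, then \eqref{eq:width} is at most $2\delta g_e^{(j)}$, which forces $u_e^{(j)}-l_e^{(j)}\le3\delta l_e^{(j)}$. So active edges have $g_e^{(j)}r_e<1$. Also $g_er_e\le1$ for all edges. Hence every edge that is active or settles at level $j$ appears in $H_j$.

The edges that settle at level $j$ contribute an error between $0$ and $3\delta H_j$. The active edges contribute $\sum s_e^{(j)}d_eX_e$, where $d_e\coloneqq g_e^{(j)}-l_e^{(j)}$. We have $d_e\le2\delta(g_e^{(j)}/r_e)^{1/2}$. This follows from \eqref{eq:width} if $g_e^{(j)}\ge\delta^2/r_e$, and from $d_e\le g_e^{(j)}$ otherwise. Thus $\sum d_e^2X_e^2\preceq4\delta^2H_j$. Conditional on $E_0,\dots,E_j$ and the independent randomness, the active set and the $d_e$ are fixed, while the signs $s_e^{(j)}$ are independent and uniform. So this contribution has norm $O(\delta\lambda)$ w.h.p. Summing over the levels proves the lemma.
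\end{proof}

We will also need to control a nonnegative sum at each level.

\begin{lemma}\label{lem:tail}
Fix $a\ge0$ with $\sum_fa_f\le\alpha$, and fix $j$. W.h.p.\ there is a set $Z$ of $O(\lambda)$ slots with $\sum_{f\notin Z}a_f^{(j)}=O(\lambda\alpha)$.
\end{lemma}
\begin{proof}
At most $2^j$ slots have $2^ja_f>\alpha$, and w.h.p.\ only $O(\lambda)$ of them lie in $E_j$. Let these form $Z$. The other slots give independent terms in $[0,\alpha]$ with total mean at most $\alpha$, so the Chernoff bound applies.
\end{proof}

\subsection{Estimating a Weight up to Its Noise}

The next lemma is the only way in which our algorithms access the graph. Sketching the squared weights is an idea of~\cite{CKL22}, and the regularization in the first step comes from~\cite{LMP13,KLMMS17}.

\begin{lemma}\label{lem:point}
For each $U\subseteq[n]$ there is an incidence sketch of dimension $\tO(|U|)$, with entries in $\{0,\pm1\}$, that has the following property. For any $h\in\sG_W$ supported inside $U$, w.h.p.\ it gives for every slot $e\subseteq U$ an interval of width at most $\sigma_e(h)$ that contains $h_e$.
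\end{lemma}

\begin{proof}
All matrices in this proof are indexed by $U$. For any coefficients $c_f$, the $|U|$ measurements $\sum_fc_fh_f\chi_f$ determine $\sum_fc_fh_f\Delta_f\psi$ for every $\psi$. At a cost of $O(B\lambda|U|)$ measurements, we can therefore apply CountSketch to $(h_f\Delta_f\psi)_f$, restricted to a known set of slots, and choose $\psi$ at recovery time. The guarantee holds for polynomially many $\psi$ chosen independently of that CountSketch.

\paragraph{Approximating the squared Laplacian.}
Put $g\coloneqq h^2$ and $M_\gamma\coloneqq L_g+\gamma I$. We compute a matrix between $\frac12M_\gamma$ and $\frac32M_\gamma$ for $\gamma=nW^2,nW^2/2,\dots$, with fresh levels and measurements for each $\gamma$. For the first value, $\gamma I$ works. For a later value, the previous matrix $K$ satisfies $\frac12M_\gamma\preceq K\preceq3M_\gamma$.

For a slot $e$, put $r_e\coloneqq\chi_e^\top M_\gamma^{-1}\chi_e$, $\tilde r_e\coloneqq\chi_e^\top K^{-1}\chi_e\ge r_e/3$, and $\psi\coloneqq K^{-1}\chi_e/\tilde r_e$. Then $\Delta_e\psi=1$ and $\sum_fg_f(\Delta_f\psi)^2\le2/\tilde r_e$. Apply CountSketch with $B=O(\lambda/\delta^2)$ to $(2^{j/2}h_f\Delta_f\psi)_{f\in E_j}$. By Lemma~\ref{lem:tail}, it estimates $y\coloneqq(g_e^{(j)})^{1/2}$ within the known error $\beta\coloneqq\delta/(8\sqrt{\tilde r_e})\le\delta/(4\sqrt{r_e})$. Squaring the nonnegative part of the resulting interval gives an interval for $g_e^{(j)}$ of width at most $4\beta y+4\beta^2$, which obeys \eqref{eq:width}. Lemma~\ref{lem:combine}, with $M=M_\gamma$ and $\delta=\lambda^{-3}$, now gives the required matrix $L_{\tilde g}+\gamma I$. Once $\gamma\le n^{-3}$, Lemma~\ref{lem:clean} yields a $4$-approximation of $L_{h^2}$.

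\paragraph{Leaving out one slot.}
Give the slots distinct labels of $O(\lambda)$ bits. For each bit position and each bit value, run the first step on the slots with that value in that position. For a slot $e$, add the approximations for all classes that do not contain $e$, and call the sum $K_e$. Every other slot is counted at least once, so
\[
 L_{h^2}-h_e^2\chi_e\chi_e^\top\preceq K_e\preceq O(\lambda)\bigl(L_{h^2}-h_e^2\chi_e\chi_e^\top\bigr).
\]
Let $\psi$ minimize $\psi^\top K_e\psi$ subject to $\Delta_e\psi=1$, and let $\hat\sigma^2=O(\lambda)\sigma_e(h)^2$ be the minimum. The vector $(h_f\Delta_f\psi)_f$ equals $h_e$ at $e$ and has norm at most $\hat\sigma$ elsewhere. A fresh CountSketch with a sufficiently large $B=O(\lambda)$ estimates $h_e$ within the known error $\hat\sigma/\sqrt B\le\sigma_e(h)/2$.
\end{proof}

\subsection{Reducing the Noise by Vertex Sampling}

The following is a form of the vertex sampling lemma of~\cite{CKL22} with the parameter dependence that we need. We write $h[U]$ for the subgraph induced by $U$.

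\begin{lemma}\label{lem:vertex}
Let $0\le h_f\le h_{\max}$ for all $f$, let $e=xy$, and let $\phi\in[0,1]^n$ have $\phi_x=0$ and $\phi_y=1$. Suppose $\sum_{f\notin Z}h_f(\Delta_f\phi)^2\le\alpha$. Let $U$ contain $x,y$ and each other vertex independently with probability $p\ge1/n$, where $p|Z|\le1/10$. With probability at least $1/2$, we have $|U|\le12pn$ and
\[
 \sigma_e(h[U])=O\Bigl(p\alpha+\min\bigl\{\alpha\sqrt{np^5},\ p\sqrt{h_{\max}\alpha}\bigr\}\Bigr).
\]
\end{lemma}

\begin{proof}
By Markov's inequality, each of the following four statements fails with probability at most $1/10$. No slot of $Z\setminus\{e\}$ lies in $U$. The size of $U$ is at most $12pn$. The outer slots in $U$ outside $Z$ have $\phi$-energy at most $10p\alpha$. The inner ones have $\phi$-energy at most $10p^2\alpha$. Assume all four.

Take the inner edges in $U$. Merge the vertices with $\phi\le1/3$ into $x$, and those with $\phi\ge2/3$ into $y$, keeping parallel edges separate. Let $C_1$ and $C_2$ be the effective conductances between $x$ and $y$ under the weights $h$ and $h^2$. Truncating $3\phi-1$ to $[0,1]$ shows that $C_1\le90p^2\alpha$. Clearly $C_2\le h_{\max}C_1$. If $C_2>0$, let $i$ be the unit electrical flow for $h^2$. Then $\sum i_f^2\le\sum|i_f|\le|U|$, so
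\[
 \frac1{C_1}\le\sum_f\frac{i_f^2}{h_f}\le\Bigl(\sum_fi_f^2\Bigr)^{1/2}\Bigl(\sum_f\frac{i_f^2}{h_f^2}\Bigr)^{1/2}\le\sqrt{\frac{|U|}{C_2}} .
\]
Thus $C_2\le|U|C_1^2$.

Let $\psi\in[0,1]^U$ attain $C_2$. An outer edge with $\Delta_f\psi\ne0$ has $|\Delta_f\phi|\ge1/3$, so such edges have total weight at most $90p\alpha$. Therefore $\sigma_e(h[U])^2\le C_2+(90p\alpha)^2$.
\end{proof}

\subsection{Proving the Upper Bound for Small Error}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:eps}]
Put $\delta\coloneqq\eps/\lambda^3$ and, for a sufficiently large constant $C$,
\[
 1/p\coloneqq C\Bigl(\lambda/\delta^2+\min\bigl\{(n\lambda^2/\delta^4)^{1/5},\ \sqrt{\lambda W}/\delta\bigr\}\Bigr).
\]
If $p<1/n$, measure all $\binom n2$ weights. Otherwise draw $O(\lambda/p^2)$ independent vertex samples $U$ at rate $p$, and discard those with more than $12pn$ vertices. For each $U$ and $j$, apply Lemma~\ref{lem:point} to the input $w$ restricted to $E_j\cap\binom U2$, and scale the intervals by $2^j$. For each $j$ and $e\in E_j$, keep the shortest interval obtained, or $[0,\infty]$ if there is none. The dimension is $\tO(n/p)=\tO(D)$.

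Fix an edge $e$ and put $r_e\coloneqq1/c_e(w)$. Let $\phi\in[0,1]^n$ attain $c_e(w)$. By Lemma~\ref{lem:tail}, w.h.p.\ the hypotheses of Lemma~\ref{lem:vertex} hold for $h=w^{(j)}$ with $\alpha=O(\lambda/r_e)$. If $e\in E_j$, we may take $h_{\max}=Ww_e^{(j)}$. Each vertex sample contains $e$ and satisfies the conclusion of that lemma with probability at least $p^2/2$. So w.h.p.\ the shortest interval has width
\[
 O\Bigl(\lambda p/r_e+\min\Bigl\{\lambda\sqrt{np^5}/r_e,\ p\sqrt{\lambda Ww_e^{(j)}/r_e}\Bigr\}\Bigr).
\]
By the choice of $p$, this obeys \eqref{eq:width}. Lemma~\ref{lem:combine}, with $g=w$ and $M=L_w$, gives the sparsifier.
\end{proof}

\section{Upper Bound for Large Approximation Factors}\label{sec:large}

This section proves the upper bound in Theorem~\ref{thm:kappa}. We may assume $2\le\kappa\le n$. Let $s=\Theta(\lambda)$ be a sufficiently large integer, and put
\[
 \bar p\coloneqq\min\Bigl\{\tfrac12,\ \max\bigl\{(\kappa^2/n)^{1/5},\sqrt{\kappa/W}\bigr\}\Bigr\},\qquad p\coloneqq\bar p/s .
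\]
Then $n/p=\tO(D')$, and either $n\bar p^5\le\kappa^2$ or $W\bar p^2\le\kappa$.

A \emph{$(\rho,p)$-sample} $H$ is obtained by sampling vertices at rate $p$ and, independently, slots at rate $\rho$. It consists of the sampled vertices and the sampled slots between them, with their input weights $w$. An edge $e\in H$ is \emph{exposed} if $\sigma_e(H)\le w_e/2$. Let $\rho_e$ be the largest rate in $\{2^{-j}:0\le j\le\lceil2\lambda\rceil\}$ at which $e$ is exposed with probability at least $1/2$ in a $(\rho,p)$-sample, conditional on $e\in H$. The smallest rate qualifies, because at that rate no other slot is sampled with probability at least $1/2$.

\begin{lemma}\label{lem:reweight}
There are weights $w^*$ with $w/\kappa\le w^*\le w$ whose leverage scores satisfy $\tau_e^*=O(\lambda^3)\rho_e$ for every edge $e$.
\end{lemma}

\subsection{Flows in Random Samples}

Put $\hat\rho_e\coloneqq8s\rho_e$, and let $T=\Theta(\lambda^2)$ be sufficiently large. Consider an edge $e$ with $T\hat\rho_e\le1$, and put $\rho\coloneqq T\hat\rho_e/10$. Let $H_e$ be a $(\rho,\bar p)$-sample conditioned to contain the endpoints of $e$ but not the slot $e$.

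\begin{lemma}\label{lem:flow}
W.h.p.\ $H_e$ carries an acyclic unit flow $i$ between the endpoints of $e$ such that
\[
 \sum_fi_f^2/w_f^2\le20/(Tw_e^2),\qquad|i_f|\le\min\{1,\hat\rho_f/\rho\}\quad\text{for every edge }f.
\]
\end{lemma}
\begin{proof}
Let $H$ be a $(\rho,\bar p)$-sample, fix an input edge $f$, and condition on its endpoints being sampled. Put $k\coloneqq\lfloor\rho/(2s\rho_f)\rfloor$. If $k\ge1$, color the slots of $H$ randomly with $k$ colors. Each color class is a $(\rho/k,\bar p)$-sample. Since $\rho/k\ge2s\rho_f$ and $\bar p=sp$, it can be coupled to contain $s$ independent $(2\rho_f,p)$-samples through the endpoints of $f$. By the maximality of $\rho_f$, the class has $\sigma_f>w_f/2$ except with probability $2^{-s}$. Superadditivity gives $\sigma_f(H)^2\ge kw_f^2/4$ w.h.p. Thus w.h.p., for every input edge $f$ with both endpoints sampled,
\[
 \frac{w_f^2}{w_f^2+\sigma_f(H)^2}\le\frac4{k+1}\le\frac{\hat\rho_f}\rho .
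\]
The same holds in $H_e$, because we condition on an event of probability $n^{-O(1)}$. Taking $f=e$ gives $\sigma_e(H_e)^2\ge Tw_e^2/20$. Let $i$ be the electrical flow in $H_e$ under the weights $w^2$. Its energy is $\sigma_e(H_e)^{-2}$, and the display bounds the leverage scores, hence the values $|i_f|$.
\end{proof}

We pass from samples to the whole graph by averaging. Suppose that $H_e$ carries some unit flow $i$ on an event $\sE$ of probability at least $1/2$. Then $\bar\imath\coloneqq\E[i\mid\sE]$ is a unit flow in the input graph. By Cauchy--Schwarz, $\bar\imath_f^{\,2}\le2\Pr[f\in H_e]\,\E[i_f^2\mid\sE]$. For any weights $w^*$ with the same support as $w$, Thomson's principle gives
\begin{equation}\label{eq:average}
 \tau_e^*\le2\rho\,\E\biggl[\bar p^2\sum_{f\text{ inner}}\frac{w_e^*}{w_f^*}i_f^2+\bar p\sum_{f\text{ outer}}\frac{w_e^*}{w_f^*}i_f^2\ \bigg|\ \sE\biggr].
\end{equation}
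Note that $\sum_{f\text{ outer}}i_f^2\le2$ for an acyclic flow.

\subsection{Finding the Reweighting}

\begin{proof}[Proof of Lemma~\ref{lem:reweight}]
We find $w^*$ with $\tau_e^*\le T\hat\rho_e$ for all $e$.

First suppose $W\bar p^2\le\kappa$, and take $w_f^*\coloneqq w_f\max\{1/\kappa,w_f/W\}$. Then $w_e^*/w_f^*$ is at most $\bar p^{-2}w_e^2/w_f^2$, and also at most $1+w_e^2/w_f^2$. If $T\hat\rho_e>1$, there is nothing to prove for $e$. Otherwise use the first bound for inner edges and the second for outer edges. Lemma~\ref{lem:flow} and \eqref{eq:average} give $\tau_e^*\le2\rho(20/T+2\bar p)<10\rho=T\hat\rho_e$.

Now suppose $n\bar p^5\le\kappa^2$. Write $w_e^*=w_e/t_e$, and choose the numbers $t_e\in[1,\kappa]$ to minimize
\[
 \ln{\det}'L_{w^*}+\sum_eT\hat\rho_e\ln t_e,
\]
where $\det'$ is the product of the nonzero eigenvalues. The derivative with respect to $\ln t_e$ is $T\hat\rho_e-\tau_e^*$. Hence $\tau_e^*\le T\hat\rho_e$ if $t_e<\kappa$, and it suffices to rule out $t_e=\kappa$. Call $e$ \emph{reduced} if $t_e>1$. A reduced edge satisfies
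\begin{equation}\label{eq:reduced}
 1\ge\tau_e^*\ge T\hat\rho_e=10\rho,
\end{equation}
so Lemma~\ref{lem:flow} applies to it. If $i$ is the flow from that lemma and $|i_f'|\le|i_f|$ for all $f$, then Cauchy--Schwarz gives
\begin{equation}\label{eq:cs}
 \sum_f\frac{w_e^*}{w_f^*}(i_f')^2\le\frac1{t_e}\sqrt{\frac{20}T}\Bigl(\sum_f(i_f')^2t_f^2\Bigr)^{1/2}.
\end{equation}

\paragraph{The total reduction is small.}
We show that $\Phi\coloneqq\sum_{f\text{ reduced}}\hat\rho_ft_f^2$ is at most $n/(2\bar p)$. Split the reduced edges into $O(\lambda^2)$ classes, so that within a class $\hat\rho_e$ is constant and $t_e\in[t,2t)$ for some $t\ge1$. Fix a class $F$, with its common value of $\rho$. Let $H$ be a $(\rho,\bar p)$-sample, now weighted by $w^*$. Given $H$, mark each of its vertices $v$ independently with probability
\[
 q_v\coloneqq\min\biggl\{1,\ \frac1{t^2}\Bigl(1+\sum_{f\ni v,\ f\in H,\ f\text{ reduced}}\hat\rho_ft_f^2/\rho\Bigr)\biggr\},
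\]
and merge all marked vertices. The expected number of marks is at most $(\bar pn+2\bar p^2\Phi)/t^2$.

Fix $e\in F$ and condition on $e\in H$, so that $H-e$ is distributed as $H_e$. Before merging, the expected leverage score of $e$ in $H$ is at least $1/4$. Otherwise it would be at most $1/2$ with probability at least $1/2$. On that event $H-e$ carries a unit flow with $\sum_fw_e^*i_f^2/w_f^*\le1$. Then \eqref{eq:average} gives $\tau_e^*\le2\rho$, contrary to \eqref{eq:reduced}.

After merging, its expected leverage score is at most $1/8$. To see this, decompose the flow $i$ of Lemma~\ref{lem:flow} into paths. From each path delete the part between its first and last marked vertices. What remains is a unit flow $i'$ in the merged graph, with $|i_f'|\le|i_f|$. If $v$ is an unmarked endpoint of $f$, then $q_v<1$, and so $|i_f|t_f^2\le t^2q_v$. Along any simple path, the sum of $q_v$ over the vertices before the first mark has expectation at most one. The same is true after the last mark. Averaging over the paths,
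\[
 \E\sum_f(i_f')^2t_f^2\le\E\sum_f|i_f'|\,|i_f|\,t_f^2\le2t^2 .
\]
By \eqref{eq:cs}, the expected leverage score is at most $\sqrt{40/T}$ plus the failure probability of Lemma~\ref{lem:flow}. This is below $1/8$.

Merging increases no leverage score, and it lowers their sum by at most the number of marks. Therefore
\[
 \tfrac18\bar p^2\rho|F|\le(\bar pn+2\bar p^2\Phi)/t^2 .
\]
The class $F$ thus contributes at most $40t^2\rho|F|/T\le(320/T)(n/\bar p+2\Phi)$ to $\Phi$. Take $T$ to be at least $1280$ times the number of classes. Summing gives $\Phi\le n/(4\bar p)+\Phi/2$, as claimed.

\paragraph{No edge is fully reduced.}
Suppose $t_e=\kappa$, and let $i$ be the flow of Lemma~\ref{lem:flow}. The outer edges contribute at most $2\kappa^2$ to $\sum i_f^2t_f^2$. The inner edges that are not reduced contribute at most the number of vertices of $H_e$. A reduced inner edge $f\in H_e$ contributes at most $\hat\rho_ft_f^2/\rho$. So the inner contribution is bounded by a random variable of mean at most $\bar pn+2+\bar p^2\Phi\le2\bar pn$. Its mean is at most $4\bar pn$ given that the flow exists. By \eqref{eq:average} and \eqref{eq:cs},
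\[
 \tau_e^*\le2\rho\sqrt{20/T}\,\bigl(2\sqrt{n\bar p^5}/\kappa+\sqrt2\,\bar p\bigr)<10\rho,
\]
which contradicts \eqref{eq:reduced}.
\end{proof}

\subsection{Proving the Upper Bound for Large Factors}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:kappa}]
Put $R\coloneqq\lceil\lambda^6/p^2\rceil$ and $B\coloneqq Rp^2$. For each rate $\rho=2^{-j}$ with $0\le j\le\lceil2\lambda\rceil$, draw $R$ independent $(\rho,p)$-samples, and write $\rho_H$ for the rate of a sample $H$. W.h.p.\ each sample has at most $2pn$ vertices, and each slot lies inside at most $2B$ of the vertex sets of each rate. We give up if this fails. Applying Lemma~\ref{lem:point} to every sample takes $\tO(n/p)$ measurements. W.h.p.\ it gives numbers $0\le l_e^H\le w_e$, with $l_e^H\ge w_e/2$ whenever $e$ is exposed in $H$.

The recovery algorithm knows neither $w^*$ nor the rates $\rho_e$. It starts from $g_e\coloneqq8\sum_{H\ni e}l_e^H/(B\rho_H)$ and, for $O(\lambda)$ rounds, replaces $g$ by
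\[
 g_e'\coloneqq8\sum_{H\ni e}\min\Bigl\{\frac{l_e^H}{B\rho_H},\ \frac{c_e(g)}{\lambda^2}\Bigr\}.
\]

\paragraph{Bounding the output from below.}
Let $y_e$ be $w_e^*/(B\rho_e)$ times the number of samples of rate $\rho_e$ that expose $e$. Normalize $L_{w^*}$ to the identity on its range. Then $L_y$ is a sum of independent matrices $Y_H$, one for each sample, with total mean at least $I/2$. To bound $\|Y_H\|$, ignore vertex sampling and exposure. This leaves a sum of independent terms with total mean at most $I/B$, each of norm at most $\tau_e^*/(B\rho_e)=O(\lambda^{-3})$ by Lemma~\ref{lem:reweight}. So $\|Y_H\|=O(\lambda^{-2})$ w.h.p. Replace $Y_H$ by zero when this bound fails. Since $\|Y_H\|\le n^{O(1)}$ always, the total mean is still at least $I/3$. The matrix Chernoff bound gives $L_y\succeq L_{w^*}/4$ w.h.p.

Initially $g\ge4y$. Whenever $g\ge4y$, we have $L_g\succeq L_{w^*}$, and so
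\[
 c_e(g)/\lambda^2\ge w_e^*/(\lambda^2\tau_e^*)\ge w_e^*/(B\rho_e).
\]
This implies $g'\ge4y$. Thus $L_g\succeq L_{w^*}\succeq L_w/\kappa$ in every round.

\paragraph{Bounding the output from above.}
Let $\theta$ be a power of two with $\lambda^2\le\theta\le n^{O(1)}$. If $L_g\preceq\theta L_w$, then
\[
 g_e'\le8\sum_{H\ni e}\min\bigl\{w_e/(B\rho_H),\ \theta c_e(w)/\lambda^2\bigr\}.
\]
The right side does not depend on $g$. Condition on the vertex sets and normalize by $L_w$. The Laplacian of the right side is then a sum of independent terms of norm at most $8\theta/\lambda^2$, with total mean of norm $O(\lambda)$. So w.h.p., for all such $\theta$, its norm is $O(\lambda+\theta/\lambda)\le\theta/2$. Initially $L_g\preceq n^{O(1)}L_w$, so after $O(\lambda)$ rounds $L_g\preceq2\lambda^2L_w$.

Hence $\kappa L_g$ is a $2\lambda^2\kappa$-approximation. For a target factor of at least $4\lambda^2$, we run this algorithm with the target divided by $2\lambda^2$. For a smaller target we use Theorem~\ref{thm:eps} with $\eps=1/3$. In both cases the dimension is $\tO(D')$.
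\end{proof}

\section{Lower Bound for Turnstile Streams}\label{sec:stream}

Turnstile algorithms were simulated by linear sketches in~\cite{LNW14,AHLW16} for very long streams, and by Jiang, Liu, and Yu~\cite{JLY26} for streams of polynomial length. Transfers between integer and real sketches appear in~\cite{GLWYZ25}, and \cite{CCY26} suggested combining such tools. We give a full proof of the version that we need. The method of conditioning on memory states and bounding the large Fourier spectrum is not new; see in particular Hosseini, Lovett, and Yaroslavtsev~\cite{HLY19}.

\begin{lemma}\label{lem:simulate}
Let $1\le\kappa\le n$. Suppose an $S$-bit algorithm computes a $\kappa$-approximation with probability at least $2/3$ on every strict stream of at most $n^{54}$ updates. Then a linear sketch of dimension $O(S+\lambda)$ computes a $\kappa(1+2n^{-2})$-approximation with probability at least $0.6$ on every input in $\sG_n$.
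\end{lemma}

\subsection{Almost-Periods of a Sum}

Put $d\coloneqq\binom n2$ and $M\coloneqq n^3$. Let $\nu$ be the law on $\Z^d$ with independent $\mathrm{Binomial}(n^{48},1/2)$ coordinates. Fix laws $\mu_1,\dots,\mu_M$ with $\mu_i\le e^H\nu$ pointwise, where $1\le H\le n^2$. Let $Y$ have law $\mu\coloneqq\mu_1*\dots*\mu_M$. An \emph{almost-period} is a vector $z\in\Z^d$ with $\|z\|_\infty\le n$ and $\TV(Y,Y+z)\le n^{-17}$.

\begin{lemma}\label{lem:period}
There is $N_0=O(H)$ such that every set of at least $N_0$ coordinates supports a nonzero almost-period.
\end{lemma}

\begin{proof}
Write $\mathrm e(a)\coloneqq\exp(2\pi\sqrt{-1}\,a)$ and $\hat\mu(\theta)\coloneqq\E\,\mathrm e(\theta\cdot Y)$ for $\theta\in(\R/\Z)^d$. Let $\|\cdot\|_{\mathbb T}$ denote the $\ell_\infty$ distance to the nearest integer point. Then $|\hat\nu(\theta)|=\prod_e|\cos\pi\theta_e|^{n^{48}}\le\exp(-n^{48}\|\theta\|_{\mathbb T}^2)$. Put $\Gamma\coloneqq\{\theta:|\hat\mu(\theta)|\ge2^{-M}\}$. By the AM--GM inequality, $\frac1M\sum_i|\hat\mu_i(\theta)|^2\ge1/4$ on $\Gamma$.

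\paragraph{Covering the large spectrum.}
We follow the Riesz product proof of Chang's lemma. Call $\theta_1,\dots,\theta_k\in\Gamma$ \emph{dissociated} if every nontrivial combination with coefficients in $\{0,\pm1\}$ has $\|\cdot\|_{\mathbb T}\ge n^{-22}$. Take such a sequence with $k\le n^3$, fix $i$, and set
\[
 F(x)\coloneqq\prod_{j=1}^k\Bigl(1+\tfrac12\operatorname{Re}\bigl(\overline{\hat\mu_i(\theta_j)}\,\mathrm e(\theta_j\cdot x)\bigr)\Bigr).
\]
Expanding the product gives $\E_\nu F\le1+3^k\exp(-n^4)\le2$. By Jensen's inequality, $\E_{\mu_i}\ln F\le H+1$. Since $\ln(1+a)\ge a-a^2$ for $|a|\le1/2$, we also have $\E_{\mu_i}\ln F\ge\frac14\sum_j|\hat\mu_i(\theta_j)|^2$. Averaging over $i$ gives $k\le16(H+1)<n^3$. Subsequences of dissociated sequences are dissociated, so this bounds the length of all of them. Fix a maximal one. Every $\theta\in\Gamma$ is then within $n^{-22}$ of a $\{0,\pm1\}$-combination of $\theta_1,\dots,\theta_k$.

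Let $I$ be a set of at least $N_0\coloneqq22k+1$ coordinates. By the pigeonhole principle on $\{0,\dots,n\}^I$, some nonzero integer vector $z$ supported on $I$ has $\|z\|_\infty\le n$ and $\|\theta_j\cdot z\|_{\mathbb T}\le n^{-22}$ for all $j$. For every $\theta\in\Gamma$ it follows that $\|\theta\cdot z\|_{\mathbb T}\le(k+dn)n^{-22}\le\eta\coloneqq n^{-18}$.

\paragraph{Bounding the distance.}
Fix a Schwartz function $G$ whose Fourier transform is even, takes values in $[0,1]$, equals one on $[-1,1]$, and vanishes outside $[-2,2]$. Put $a_j\coloneqq\eta G(\eta j)$ and $f(x)\coloneqq\sum_{j\in\Z}a_j\mu(x-jz)$. By Poisson summation, $\sum_ja_j\mathrm e(ju)$ lies in $[0,1]$ and equals one when $\|u\|_{\mathbb T}\le\eta$. So $\hat f=\hat\mu$ on $\Gamma$, and $|\hat f-\hat\mu|\le2^{-M}$ elsewhere. Hence $|f-\mu|\le2^{-M}$ pointwise. Also $\|f-f(\cdot-z)\|_1\le\sum_j|a_j-a_{j-1}|\le\eta\|G'\|_1$. Summing over the supports of $\mu$ and of its shift,
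\[
 \|\mu-\mu(\cdot-z)\|_1\le\eta\|G'\|_1+4(n^{51}+1)^d\,2^{-M}\le n^{-17}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:subspace}
There is a real matrix $A$ with $O(H)$ rows that has the following property. For every $x\in\ker A$ with $\|x\|_2\le n^{13}$, some $z\in\Z^d$ satisfies $\|z-x\|_\infty\le(d+1)n$ and $\TV(Y,Y+z)\le1/n$.
\end{lemma}

\begin{proof}
The convex hull $\mathcal K$ of the almost-periods is symmetric. By John's theorem there is a centered ellipsoid $\sE$ in its span with $\sE\subseteq\mathcal K\subseteq\sqrt d\,\sE$. Let $V$ be spanned by the semi-axes of $\sE$ of length at least $n^{-3}$. Let the $N$ rows of $A$ be an orthonormal basis of $V^\perp$. Then every almost-period $z$ has $\|Az\|_2\le\sqrt d\,n^{-3}<1/d$.

Suppose $N\ge N_0$, and choose a set $I$ of $N$ columns that maximizes $|\det A_I|$. By Cramer's rule, the entries of $A_I^{-1}A$ lie in $[-1,1]$, so $\|A_I^{-1}\|=\|A_I^{-1}A\|\le d$. Every nonzero integer vector $z$ supported on $I$ then has $\|Az\|_2\ge1/d$. This contradicts Lemma~\ref{lem:period}, so $N<N_0$.

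Any $x\in V$ with $\|x\|_2\le n^{13}$ lies in $n^{16}\mathcal K$. By Carath\'eodory's theorem, $x=\sum_{j=1}^{d+1}\alpha_jz_j$ for almost-periods $z_j$ and numbers $\alpha_j\ge0$ with sum $n^{16}$. The vector $z\coloneqq\sum_j\lfloor\alpha_j\rfloor z_j$ works, by the triangle inequality for $\TV$.
\end{proof}

\subsection{Proving the Bounds for Turnstile Streams}

\begin{proof}[Proof of Lemma~\ref{lem:simulate}]
We may assume $S\le n^2$. We present an integer vector to the algorithm as a canonical shortest sequence of unit updates. Draw the algorithm's random string, feed it independent vectors $X_1,\dots,X_M\sim\nu$, and record its state after each one.

Given the random string and these states, the $X_i$ are independent. The law $\mu_i$ of $X_i$ is $\nu$ conditioned on leading from one recorded state to the next. There are at most $2^S$ possible next states, so the conditioning event has measure below $2^{-S}/(100M)$ with probability at most $1/(100M)$. Hence, with probability at least $0.99$, we have $\mu_i\le e^H\nu$ for all $i$, where $H\coloneqq\ln(100M2^S)$. In that case our sketch is the matrix $A$ of Lemma~\ref{lem:subspace}. Otherwise we give up.

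Given $Aw$, the recovery algorithm takes the lexicographically first $w'\in\sG_n$ with $Aw'=Aw$. It draws a fresh $Y\sim\mu$ and a uniform $\xi\in\{0,\dots,n^6\}^d$. It then resumes the streaming algorithm from the last recorded state and feeds it $\lceil n^{11}w'\rceil+\xi-Y$.

Compare this with feeding it $\lceil n^{11}w\rceil+\xi-Y$. Apply Lemma~\ref{lem:subspace} to $x=n^{11}(w-w')$. The two vectors differ by $z$ plus an integer vector with entries of magnitude at most $n^3$. Absorbing $z$ into $Y$ costs at most $1/n$ in total variation, and absorbing the rest into $\xi$ costs at most $dn^3/n^6\le1/n$.

Averaged over the recorded states, the second experiment is a run of the algorithm on the stream
\[
 X_1,\ \dots,\ X_M,\ \lceil n^{11}w\rceil+\xi-\textstyle\sum_iX_i .
\]
This stream is strict, has at most $n^{54}$ updates, and is independent of the random string. So with probability at least $2/3-0.01-2/n\ge0.6$, our output is a $\kappa$-approximation for some weight vector that exceeds $n^{11}w$ by between $0$ and $2n^6$ in each coordinate. Dividing it by $n^{11}$ gives $\hL$ with $L_w\preceq\hL\preceq\kappa(L_w+2n^{-4}I)$. Lemma~\ref{lem:clean} finishes the proof.
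\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stream}]
The lower bound for $\kappa$-approximations follows from Lemma~\ref{lem:simulate} and Theorem~\ref{thm:kappa} with $W=n$. For sparsifiers we may assume $\eps\ge1/n$, since the bound is already $\Omega(n^2)$ at $\eps=1/n$. Rescale the output and apply Lemma~\ref{lem:simulate} with $\kappa=(1+\eps)/(1-\eps)$. Scaling back gives a sketch of dimension $O(S+\lambda)$ for $(1\pm3\eps/2)$-spectral sparsifiers on $\sG_n$, and Theorem~\ref{thm:eps} applies.

For the upper bounds, the sketches of Sections~\ref{sec:small} and~\ref{sec:large} have entries in $\{0,\pm1\}$. On a stream of polynomial length, the final graph lies in $\sG_W$ for some $W=n^{O(1)}$, and each measurement fits in $O(\lambda)$ bits.
\end{proof}

\end{document}
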